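\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{T}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sw}{\mathsf{w}}

\begin{document}

\title{Pulsating and chaotic Thual-Fauve pulses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic-quintic complex Ginzburg-Landau equation
\begin{equation*}
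u_t=m_0u_{xx}+m_1u+m_2|u|^2u+m_3|u|^4u,\qquad x\in\R,
\end{equation*}
in the subcritical regime of Thual and Fauve. Simulations have indicated since 1994 that a single pulse of this equation can pulsate, double its period and become chaotic. We prove that such solutions exist.

Along suitable paths of coefficients, close to the $L^2$-critical Schr\"odinger equation, a first return map of the flow in $H^1(\R)$, taken modulo phase and translation, is arbitrarily $C^1$-close to the quadratic family $\sx\mapsto M-\sx^2$, $0\le M\le2$. Hence there are open sets of coefficients with exponentially stable pulsating pulses, making any prescribed number of returns per period. There is also an open set of coefficients for which an attractor, made of exponentially localized single pulses, contains a horseshoe. No forcing is added to the equation, and the proof is not computer assisted.
\end{abstract}

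\maketitle

\section{Introduction}

Thual and Fauve \cite{TF} used the equation
\begin{equation}\label{cgl}
u_t=m_0u_{xx}+m_1u+m_2|u|^2u+m_3|u|^4u
\end{equation}
to explain how a subcritical instability can remain confined to a bounded part of an extended medium. Their coefficients belong to the open set
\begin{equation*}
\cM=\{m\in\C^4:\ \Re m_0>0,\ \Re m_1<0,\ \Re m_2>0,\ \Re m_3<0\},
\end{equation*}
and they computed stable standing pulses $e^{i\omega t}U(x)$. Such pulses were analyzed by de Mottoni and Schatzman \cite{MS} for nearly real coefficients, and by Kapitula and Sandstede \cite{KaS} near the cubic Schr\"odinger equation.

A standing pulse accounts for the confinement, but it has no dynamics of its own, whereas one of the motivating examples of \cite{TF} is a turbulent patch in a laminar flow. One would therefore like to know whether \eqref{cgl} can confine chaos. Numerically it can: Deissler and Brand \cite{DB} found localized solutions whose modulus varies periodically or chaotically. Pulsating and chaotic pulses, and the period doublings between them, have since become a standard topic in the theory of mode-locked lasers \cite{AST,SGGA}. Our aim is to prove that they exist.

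Let
\begin{equation*}
Q(x)=(\cosh2x)^{-1/2},\qquad
\cH^k=\Bigl\{w\in H^k(\R;\C):\ \Im\int wQ=\Re\int wQ'=0\Bigr\}.
\end{equation*}
A function which is close in $H^1$ to a translate of $e^{i\vartheta}Q$ can be written in a unique way as $e^{i\vartheta_0}w(\cdot-x_0)$, with $w\in\cH^1$ close to $Q$. We call $w$ its \emph{profile}. Equation \eqref{cgl} induces a local semiflow on profiles. Our first result says that this semiflow reproduces the whole quadratic family $f_M(\sx)=M-\sx^2$.

\begin{T}[Theorem \ref{thm:quadratic}]
For every $\eta>0$ there is a continuous path in $\cM$ along which the semiflow has a first return map, on a piece of hypersurface of $\cH^1$, of the form
\begin{equation*}
P(\sx,\sy)=(M-\sx^2,0)+r(\sx,\sy),\qquad \|r\|_{C^1}\le\eta .
\end{equation*}
Here $|\sx|\le2$, the variable $\sy$ ranges over a neighborhood of $0$ in a Hilbert space, and $M$ takes all values in $[0,2]$ along the path. The same description holds for all coefficients close enough to the path.
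\end{T}

Since $P$ describes all nearby $H^1$ data, with no symmetry or decay imposed on them, it gives stability as well as existence.

\begin{T}[consequences of Theorem \ref{thm:chaos}]
\leavevmode
\begin{enumerate}
\item[(i)] For every $n\ge1$ there is a nonempty open subset of $\cM$ on which \eqref{cgl} has a localized solution whose modulus is periodic and not constant in time, and which makes exactly $n$ returns per period. This solution is exponentially stable in $H^1$, up to shifts of time, space and phase.
\item[(ii)] There is a nonempty open subset of $\cM$ on which \eqref{cgl} has an attractor, compact modulo phase and translation, with the following properties. Each of its solutions stays close to a single copy of $Q$ and satisfies
\begin{equation*}
|u(x,t)|\le Ce^{-\delta|x-x_0|},\qquad (x,t)\in\R^2 .
\end{equation*}
The attractor contains a horseshoe, on which $P$ is conjugate to the shift on the two-sided sequences of $0$'s and $1$'s without two consecutive $1$'s. In particular, $P$ has positive topological entropy.
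\end{enumerate}
\end{T}

For any $N$, stable pulsations with $1,2,4,\dots,2^N$ returns per period and the horseshoe are all met along one path of coefficients.

These results have two limitations. They are perturbative: the oscillation of the pulse is slow and small, and our coefficients are not those of the simulations. Also, the horseshoe is of saddle type inside the attractor. We do not prove that typical solutions are chaotic, which would call for a theorem of Benedicks-Carleson type \cite{BC} in infinite dimension.

Here is an informal account of the mechanism. The solitons $\omega^{1/4}Q(\sqrt\omega\,x)$ of the equation $u_t=i(u_{xx}+3|u|^4u)$ all have the same mass. As a result, a perturbed soliton has three slow internal variables instead of one: its width, its chirp and its excess of mass. The chirp drives the width, and the excess of mass drives the chirp. Now add the small term
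\begin{equation*}
\gamma\bigl(u_{xx}-u+\pi|u|^2u-|u|^4u\bigr).
\end{equation*}
It gives the soliton of frequency $\omega$ the net gain $-\gamma(\sqrt\omega-1)^2$, so that the width acts back on the mass, quadratically. After a fine adjustment of the coefficients, the height of the pulse oscillates by a multiple of $\gamma^2\xi(\gamma t)$, where
\begin{equation}\label{jerk}
\xi'''+2\xi''+b\xi'+\xi^2=c .
\end{equation}
The numbers $b$ and $c$ can be chosen freely. For some of them \eqref{jerk} has a homoclinic loop to a saddle-focus, and the quadratic family appears near this loop.

One might hope to justify \eqref{jerk} by a center manifold reduction, but the required spectral gap is missing. In the time $\gamma t$, the essential spectrum reaches the line $\Re\lambda=-1$, while \eqref{jerk} contracts volumes at the rate $2$. Thus the radiation decays more slowly than the stable direction of any chaotic orbit of \eqref{jerk}. We therefore keep the radiation as a variable of the return map. We prove that it decays at a rate independent of $\gamma$, and we choose orbits of \eqref{jerk} with a very long return time.

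The article is organized as follows. Section \ref{sec:nls} recalls the spectral theory of $Q$ and computes the trace which gives the coefficient $2$ in \eqref{jerk}. Section \ref{sec:pulse} constructs a degenerate standing pulse, and Section \ref{sec:decay} proves the uniform decay of the radiation around it. In Section \ref{sec:reduced} we derive \eqref{jerk} with $C^1$ error bounds. We study its return map in Section \ref{sec:return}, and we prove the theorems in Section \ref{sec:main}. The homoclinic loop is constructed in the appendix.

The closest rigorous work that we know is by Turaev and Zelik \cite{TZ}. They add to \eqref{cgl} a small forcing term which breaks the phase symmetry, and they prove chaos for a pair of widely separated pulses, through an equation of the same type as \eqref{jerk}. In their solutions each pulse essentially keeps its shape; the chaotic variables are the distance and the two phases. For a forced Schr\"odinger equation on a circle, see the survey \cite{Li}. We know of no earlier proof of chaos, or of stable period-doubled pulsations, for a single pulse of \eqref{cgl}. The recent article \cite{GZL} reviews the stability theory of pulses and the numerical approaches to it.

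Several of our ingredients are classical. Formal finite dimensional models of pulsating pulses are given in \cite{TAA,MC}, and the three slow variables are those of the formal modulation theory of critical self-focusing \cite{FP}. Equations such as \eqref{jerk} were put forward as normal forms for chaos in \cite{ACST}. Ib\'a\~nez and Rodr\'\i guez \cite{IR} proved that they have saddle-focus loops, starting from an explicit solution due to Kuramoto and Tsuzuki \cite{KT}. The appendix follows their plan; we give a full proof because we need a loop of a specified type. The dynamics near such loops goes back to Shilnikov \cite{Sh}; see also \cite{GS,OS}.

\section{The conservative equation and its linearized operator}\label{sec:nls}

We regard $L^2(\R;\C)$ as a real Hilbert space with the product $(u,v)=\Re\int u\bar v$. The norm of $H^k$ is $|\cdot|_k$. Analytic means real analytic, and spectral statements refer to complexified spaces.

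The function $Q$ satisfies $Q''-Q+3Q^5=0$, and
\begin{equation}\label{ints}
\int Q^2=\frac\pi2,\qquad\int Q^4=1,\qquad\int Q^6=\int Q'^2=\frac\pi4 .
\end{equation}
The linearization of $u_t=i(u_{xx}+3|u|^4u)$ at $e^{it}Q$ is $\cL_0=-iH$, where
\begin{equation*}
Hv=L_+\Re v+iL_-\Im v,\quad L_+=-\partial_x^2+1-15Q^4,\quad L_-=-\partial_x^2+1-3Q^4 .
\end{equation*}
The kernels of $L_+$ and $L_-$ are spanned by $Q'$ and $Q$. Let $Q_1=Q/2+xQ'$, and let $\rho$ be the even $H^2$ solution of $L_+\rho=x^2Q$. Direct computation gives
\begin{equation}\label{ids}
L_+Q_1=-2Q,\quad L_-(x^2Q)=-4Q_1,\quad L_+Q=-12Q^5,\quad L_+Q^3=-8Q^3 .
\end{equation}

We use the following known facts.

\begin{proposition}\label{prop:known}
\leavevmode
\begin{enumerate}
\item[(i)] Zero is an isolated eigenvalue of $\cL_0$. The range of its spectral projection $\Pi_0$ is spanned by $iQ$, $Q_1$, $ix^2Q$, $\rho$, $Q'$ and $ixQ$. The kernel of $\Pi_0$ is the orthogonal complement of $i\operatorname{ran}\Pi_0$.
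\item[(ii)] On $H^1\cap\ker\Pi_0$, the form $(Hz,z)$ is equivalent to $|z|_1^2$.
\item[(iii)] The operator $\cL_0$ has no nonzero eigenvalue, isolated or embedded.
\end{enumerate}
\end{proposition}

Parts (i) and (ii) are due to Weinstein \cite{We}; see also \cite[Section 2.1]{CGNT}. For (iii) see Perelman \cite{Pe} and Krieger and Schlag \cite[Section 2]{KS}.

The next lemma is responsible for the damping in \eqref{jerk}.

\begin{lemma}\label{lem:trace}
Let $F_1(u)=u''-u+\pi|u|^2u-|u|^4u$, and let $S$ be a bounded symmetric operator which preserves parity. The trace of $\Pi_0\bigl(DF_1(Q)+iS\bigr)\Pi_0$ equals $-2$ on even functions, and $-2$ on odd functions.
\end{lemma}

\begin{proof}
On real parts, $\Pi_0$ acts as the projection $\Pi_+$ onto the span of $Q_1,\rho,Q'$ along $\{Q,x^2Q,xQ\}^\perp$. On imaginary parts it acts as the transpose of $\Pi_+$. Hence $\Pi_0i$ is antisymmetric, and $iS$ contributes nothing.

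The operator $DF_1(Q)$ acts on real and imaginary parts by two symmetric operators, whose mean is
\begin{equation*}
T=\partial_x^2-1+2\pi Q^2-3Q^4 .
\end{equation*}
So we have to show that $\Pi_+T\Pi_+$ has trace $-1$ in each parity. We have
\begin{gather*}
TQ=2\pi Q^3-6Q^5,\qquad TQ'=(2\pi Q^2-18Q^4)Q',\\
TQ_1=2Q+(2\pi Q^2-18Q^4)Q_1 .
\end{gather*}
By \eqref{ints}, the odd trace is $(xQ,TQ')/(xQ,Q')=(\pi/4)/(-\pi/4)=-1$.

Put $I=\int x^2Q^2$ and $J=\int x^2Q^4$. Integration by parts gives
\begin{equation*}
(Q^{2j-1},Q_1)=\frac{j-1}{2j}\int Q^{2j},\qquad
(x^2Q^{2j-1},Q_1)=\frac{j-3}{2j}\int x^2Q^{2j}.
\end{equation*}
From \eqref{ids} and the symmetry of $L_+$ we then get
\begin{equation*}
(Q,\rho)=I/2,\qquad(Q^3,\rho)=-J/8,\qquad(Q^5,\rho)=-I/12 .
\end{equation*}
Moreover $(Q,Q_1)=0$ and $(Q,TQ_1)=\pi/2-\pi/2=0$. Thus the pairings of $(Q,x^2Q)$ with $(\rho,Q_1)$ and with $(T\rho,TQ_1)$ are both triangular matrices. The even trace is therefore
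\begin{equation*}
\frac{(TQ,\rho)}{(Q,\rho)}+\frac{(x^2Q,TQ_1)}{(x^2Q,Q_1)}
=\frac{I/2-\pi J/4}{I/2}-\frac{2I-\pi J/2}{I}=-1 .\qedhere
\end{equation*}
\end{proof}

\section{A degenerate standing pulse}\label{sec:pulse}

For real parameters $(\gamma,\alpha,\mu_2,\mu_3)$ near $(0,0,\pi,-1)$, define
\begin{equation*}
F(u)=i\bigl(u''+\alpha|u|^2u+3|u|^4u\bigr)+\gamma\bigl(u''-u+\mu_2|u|^2u+\mu_3|u|^4u\bigr).
\end{equation*}

\begin{lemma}\label{lem:fold}
There are analytic functions $\mu_2(\gamma,\alpha)$ and $\mu_3(\gamma,\alpha)$, equal to $\pi$ and $-1$ at the origin, with the following property. For $(\gamma,\alpha,\omega)$ near $(0,0,1)$, there are an even $U_\omega\in\cH^3$ and a real $\kappa(\omega)$, analytic in $(\gamma,\alpha,\omega)$, such that
\begin{equation}\label{fold}
F(U_\omega)=\bigl(i\omega+\gamma\kappa(\omega)\bigr)U_\omega,\qquad\kappa(1)=\kappa'(1)=0 .
\end{equation}
For $\gamma=\alpha=0$ we have $U_\omega=\omega^{1/4}Q(\sqrt\omega\,\cdot)$ and $\kappa(\omega)=-(\sqrt\omega-1)^2$.
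\end{lemma}

\begin{proof}
Leave $\mu_2$ and $\mu_3$ free, and consider the equation $F(U)=(i\omega+k)U$ for even $U\in\cH^3$ and $k\in\R$. At $\gamma=\alpha=0$, $\omega=1$, its linearization at $(Q,0)$ is
\begin{equation*}
(v,k)\mapsto L_-\Im v-kQ-iL_+\Re v .
\end{equation*}
This is an isomorphism onto the even functions of $H^1$, so the implicit function theorem applies. The scalar product of the equation with $U$ gives $k=\gamma\kappa$, where
\begin{equation*}
\kappa=-1+|U|_0^{-2}\int\bigl(-|U'|^2+\mu_2|U|^4+\mu_3|U|^6\bigr).
\end{equation*}
For $\gamma=\alpha=0$ the solution is $\omega^{1/4}Q(\sqrt\omega\,\cdot)$, and by \eqref{ints}
\begin{equation*}
\kappa=-1+\frac{2\mu_2}\pi\sqrt\omega+\frac{\mu_3-1}2\,\omega .
\end{equation*}
The equations $\kappa(1)=\kappa'(1)=0$ then form an invertible linear system for $(\mu_2,\mu_3)$, with solution $(\pi,-1)$. We apply the implicit function theorem once more.
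\end{proof}

From now on $\mu_2$ and $\mu_3$ have these values, and $U=U_1$.

If $u=e^{i\vartheta(t)}w(x-x_0(t),t)$ solves $u_t=F(u)$, its profile $w$ solves
\begin{equation*}
w_t=\cF(w)=F(w)-i\Omega(w)w+V(w)w' .
\end{equation*}
The real numbers $\Omega=\dot\vartheta$ and $V=\dot x_0$ are determined by the condition $\cF(w)\in\cH^0$. They are analytic functions of $w$ near $Q$ in $\cH^1$. Conversely, a solution $w$ gives back a solution $u$ by integration of $\Omega$ and $V$. Relation \eqref{fold} reads
\begin{equation}\label{curve}
\cF(U_\omega)=\gamma\kappa(\omega)U_\omega .
\end{equation}
In particular $\cF(U)=0$, and we can write
\begin{equation*}
\cF(U+v)=\cA v+\cN(v).
\end{equation*}
Here $\cA$ is linear, while $\cN$ is analytic from a neighborhood of $0$ in $\cH^1$ to $\cH^0$, and $\cN(v)=O(|v|_1^2)$.

The operator $\cL=DF(U)-i$ annihilates $iU$ and $U'$. Let $\cP$ be the projection onto $\cH^0$ along these two vectors. Then $\cA\cP=\cP\cL$, that is, $\cA$ is the operator induced by $\cL$ on the quotient. For $\gamma>0$ it is sectorial, so the profile equation defines a local semiflow on $\cH^1$, smooth in the time and the data for $t>0$ \cite[Chapter 3]{He}.

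As an operator from $H^2$ to $L^2$, $\cL$ is analytic in $(\gamma,\alpha)$. Hence $\Pi_0$ continues to an analytic family of spectral projections $\Pi$ of $\cL$ \cite[Chapter VII]{Kat}. The range of $\cP\Pi$ is the sum of a three dimensional space $\cE$ of even functions and a line $\cE_o$ of odd functions. We obtain an $\cA$-invariant decomposition
\begin{equation*}
\cH^0=\cE\oplus\cY^0,\qquad\cY^0=\cE_o\oplus\cP\ker\Pi ,
\end{equation*}
which is analytic in the parameters. We set $\cY^k=\cY^0\cap H^k$.

By \eqref{curve}, the vector $e=\partial_\omega U_\omega|_{\omega=1}$ lies in the kernel of $\cA$. So the characteristic polynomial of $\cA$ on $\cE$ has the form
\begin{equation*}
\lambda^3+\tau\lambda^2+\sigma\lambda .
\end{equation*}
Choose an analytic family of linear forms $\ell_1$ which vanish on $\cY^0$ and satisfy $\ell_1e=1$. Put $\ell_2=\ell_1\cA$ and $\ell_3=\ell_1(\cA^2+\tau\cA+\sigma)$. Then
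\begin{equation}\label{forms}
\ell_1\cA=\ell_2,\qquad\ell_2\cA=\ell_3-\tau\ell_2-\sigma\ell_1,\qquad\ell_3\cA=0,\qquad\ell_3e=\sigma .
\end{equation}
For $\gamma=\alpha=0$, relations \eqref{ids} give $\cA^2\rho/8=Q_1/2=e$, so $\cA$ is a single nilpotent Jordan block on $\cE$. Therefore $\ell_1,\ell_2,\ell_3$ are coordinates on $\cE$ for all small $(\gamma,\alpha)$.

\begin{lemma}\label{lem:tune}
Let $b$ range over a compact interval. For small $\gamma$, there is an analytic function $\alpha(\gamma,b)$, vanishing at $\gamma=0$, for which
\begin{equation*}
\sigma=b\gamma^2,\qquad\tau=2\gamma+O(\gamma^2),\qquad\cA|_{\cE_o}=-2\gamma+O(\gamma^2).
\end{equation*}
At $\gamma=0$ we have $\ell_3=C_0(Q,\cdot)$, with $C_0=16/I$.
\end{lemma}

\begin{proof}
Let $\gamma=0$ and let $\alpha$ be small. Then $(w,\cF(w))=0$ identically, so the form $(U,\cdot)$ vanishes on the range of $\cA$. It also vanishes on odd functions, hence on $\cY^0$. Since $\cA$ has rank two on $\cE$, it follows that $\ell_3=C(\alpha)(U,\cdot)$. At $\alpha=0$ we have $\ell_3\rho=8$ and $(Q,\rho)=I/2$, so $C(0)=C_0$.

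At $\alpha=0$ we also have $L_+\partial_\alpha U=Q^3$, that is, $\partial_\alpha U=-Q^3/8$. By scaling, the mass of $U_\omega$ depends only on $\alpha/\sqrt\omega$. Hence
\begin{equation*}
|U_\omega|_0^2=\frac\pi2-\frac{\alpha}{4\sqrt\omega}+O(\alpha^2),\qquad
\sigma=C(\alpha)(U,e)=\frac\alpha I+O(\alpha^2).
\end{equation*}
So the equation $\sigma(\gamma,\alpha)=b\gamma^2$ can be solved for $\alpha$.

With this choice,
\begin{equation}\label{expand}
\cL=\cL_0+\gamma\cL_1+O(\gamma^2),\qquad\cL_1=DF_1(Q)+iS,
\end{equation}
as operators from $H^2$ to $L^2$. Here $S$ is the multiplication by an even matrix function, independent of $b$, which tends to $0$ at infinity. It is symmetric, because the derivative of $u\mapsto\alpha|u|^2u+3|u|^4u$ is symmetric at every point. In each parity, the sum of the small eigenvalues of $\cL$ is $\gamma\operatorname{tr}(\Pi_0\cL_1\Pi_0)+O(\gamma^2)$. Passing from $\cL$ to $\cA$ removes one zero eigenvalue in each parity, and Lemma \ref{lem:trace} concludes the proof.
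\end{proof}

In the rest of the article $\alpha=\alpha(\gamma,b)$, and $\gamma$ is small and positive. All estimates are uniform for $b$ in a compact interval.

\section{Decay of the radiation}\label{sec:decay}

The nonlinear gain and the damping are both of order $\gamma$, so an energy estimate alone does not show that the damping prevails. We use in addition that the gain is localized and that $\cL_0$ has no eigenfunction in $\ker\Pi_0$.

\begin{lemma}\label{lem:resolvent}
There is $C$ such that, for all small $\gamma>0$, all $\Re\lambda\ge0$ and all $y\in\cY^2$,
\begin{equation*}
\gamma|y|_2\le C|(\cA-\lambda)y|_0 .
\end{equation*}
\end{lemma}

\begin{proof}
On $\cE_o$ this follows from Lemma \ref{lem:tune}. The map $\cP:\ker\Pi\to\cP\ker\Pi$ has the inverse $1-\Pi$ and conjugates $\cL$ to $\cA$. Both maps are uniformly bounded in $H^k$ for $k\le2$. So it is enough to prove the estimate for $\cL$ on $\ker\Pi$.

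Let $y\in H^2\cap\ker\Pi$ and $z=(1-\Pi_0)y$. Since $y-z=(\Pi_0-\Pi)y$, we have $|y-z|_2\le C\gamma|y|_0$. By \eqref{expand},
\begin{equation}\label{zeq}
(1-\Pi_0)\cL y=\cL_0z+\gamma(z''-z+K_1z)+O(\gamma^2|z|_2),\qquad Hz=z-z''+K_2z .
\end{equation}
The operators $K_1$ and $K_2$ do not depend on $\gamma$. They are bounded on $L^2$ and compact from $H^2$ to $L^2$. Note also that $\Re(\cL_0z,Hz)=0$.

Suppose that the estimate fails. Then there are $\gamma_n\to0$, $\Re\lambda_n\ge0$ and $y_n\in\ker\Pi$ such that $|z_n-z_n''|_0=1$ and $|(\cL-\lambda_n)y_n|_0=o(\gamma_n)$. Apply $1-\Pi_0$ and take the product with $Hz_n$. By \eqref{zeq} and Proposition \ref{prop:known}(ii),
\begin{equation*}
0\le\gamma_n^{-1}\Re\lambda_n\,(Hz_n,z_n)\le-1+C|K_1z_n|_0+C|K_2z_n|_0+o(1).
\end{equation*}
By compactness, a subsequence of $z_n$ has a weak limit $z\ne0$ in $H^2$. Then $|z_n|_0$ is bounded below, while $\lambda_nz_n=\cL_0z_n+o(1)$ is bounded in $L^2$. So we may assume that $\lambda_n$ converges. In the limit, $z\in\ker\Pi_0$ is an eigenfunction of $\cL_0$. This contradicts Proposition \ref{prop:known}.
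\end{proof}

From now on we use the slow time $s=\gamma t$.

\begin{lemma}\label{lem:decay}
There are positive constants $C_*$ and $c_*$, independent of $\gamma$ and of $s_1>0$, such that the solutions of $Y_s=\gamma^{-1}\cA Y+h$ in $\cY^0$ satisfy
\begin{equation}\label{maxreg}
\sup_{[0,s_1]}e^{c_*s}|Y|_1+\|e^{c_*s}Y\|_{L^2(0,s_1;H^2)}
\le C_*\bigl(|Y(0)|_1+\|e^{c_*s}h\|_{L^2(0,s_1;L^2)}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We first take $c_*=0$. Let $E(Y)$ be the sum of $(Hz,z)$, where $z=(1-\Pi_0)(1-\Pi)Y$, and of the squared norm of the component of $Y$ in $\cE_o$. This form is uniformly equivalent to $|Y|_1^2$. By \eqref{zeq},
\begin{equation}\label{energy}
\frac{d}{ds}E(Y)+C^{-1}|Y|_2^2\le C|Y|_1^2+C|h|_0^2 .
\end{equation}
Gronwall's lemma gives \eqref{maxreg} for $s_1\le1$.

Since $\cA$ is sectorial, Lemma \ref{lem:resolvent} shows that the closed right half-plane lies in the resolvent set of $\gamma^{-1}\cA$ on $\cY^0$. There, the resolvent is uniformly bounded from $\cY^0$ to $\cY^2$. By Plancherel's theorem,
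\begin{equation*}
\|Y\|_{L^2(0,s_1;H^2)}\le C\|h\|_{L^2(0,s_1;L^2)}\qquad\text{if }Y(0)=0 .
\end{equation*}
For a general solution, we apply this to $\min(s,1)Y$ and use the bound on $[0,1]$. This estimates the second term of \eqref{maxreg}. Integration of \eqref{energy} then estimates the first.

Finally, $e^{c_*s}Y$ solves the same equation with the right hand side $e^{c_*s}(h+c_*Y)$. The extra term is absorbed if $c_*$ is small.
\end{proof}

\section{The reduced equation}\label{sec:reduced}

Put $K=\pi C_0/8$. For $(b,c)$ in a compact subset of $\R^2$, we consider
\begin{equation}\label{family}
u_t=F(u)+\frac{c\gamma^5}{4K^2}\,u .
\end{equation}
This is equation \eqref{cgl} with
\begin{equation*}
m_0=\gamma+i,\qquad m_1=-\gamma+\frac{c\gamma^5}{4K^2},\qquad m_2=\gamma\mu_2+i\alpha,\qquad m_3=\gamma\mu_3+3i .
\end{equation*}
These coefficients belong to $\cM$ when $\gamma$ is small and positive. We write \eqref{jerk} as a system for $X\in\R^3$, with $X_1=\xi$:
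\begin{equation}\label{ode}
X_s=f(X)=\bigl(X_2,\ X_3-2X_2-bX_1,\ c-X_1^2\bigr).
\end{equation}

\begin{lemma}\label{lem:normal}
There are analytic coordinates $(X,Y)\in\R^3\times\cY^1$ near $U$ in $\cH^1$, valid on any given ball once $\gamma$ is small, in which the profile equation of \eqref{family} is
\begin{equation}\label{system}
X_s=f(X)+\sqrt\gamma\,g(X,Y),\qquad Y_s=\gamma^{-1}\cA Y+\sqrt\gamma\,h(X,Y).
\end{equation}
On this ball, $g$ and $h$ are bounded in $C^2$ uniformly in $\gamma$, with values in $\R^3$ and $\cY^0$. Moreover
\begin{equation}\label{small}
|h(X,0)|_0\le C\gamma,\qquad w=U+\frac{\gamma^2}{2K}X_1Q_1+O(\gamma^{5/2})\quad\text{in }H^1 .
\end{equation}
The reflection $x\mapsto-x$ fixes $X$ and acts on $Y$ by reflection.
\end{lemma}

\begin{proof}
Let $v=w-U$, let $y$ be its component in $\cY^1$, and put
\begin{equation*}
v_1=\ell_1v,\qquad v_2=\ell_2v,\qquad v_3=\ell_3v+\tfrac12C_0|v|_0^2 .
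\end{equation*}
Then $(v_1,v_2,v_3,y)$ are analytic coordinates on a ball of fixed radius. At $\gamma=0$ we have $v_3=\frac12C_0(|w|_0^2-|Q|_0^2)$, which is conserved.

Suppose first that $c=0$. By \eqref{forms},
\begin{equation*}
\dot v_1=v_2+R_1,\quad\dot v_2=v_3-\tau v_2-\sigma v_1+R_2,\quad\dot v_3=\gamma R_3,\quad\dot y=\cA y+R_4 .
\end{equation*}
The $R_j$ are analytic in $(\gamma,b)$ and in $v\in\cH^1$, and they are $O(|v|_1^2)$. For $R_3$ this needs a comment. We have $\dot v_3=\ell_3\cN(v)+C_0(v,\cA v+\cN(v))$. This expression is analytic on $\cH^1$ after an integration by parts, and it vanishes identically at $\gamma=0$.

We need the coefficients of $v_1^2$ in $R_2$ and $R_3$ at $\gamma=0$. We read them on the curve $w=U_\omega$. At $\gamma=0$, this curve satisfies
\begin{equation*}
v_1=\omega-1+O\bigl((\omega-1)^2\bigr),\qquad(v_2,y)=O\bigl((\omega-1)^2\bigr),\qquad v_3=0,
\end{equation*}
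and it consists of equilibria. So $R_2$ vanishes on it, and the first coefficient is $0$. Next, \eqref{curve} gives $R_3=\kappa(\omega)\bigl(\ell_3U_\omega+C_0(v,U_\omega)\bigr)$ on the curve, for every $\gamma$. At $\gamma=0$ this equals
\begin{equation*}
C_0\kappa(\omega)|U_\omega|_0^2=-\frac{\pi C_0}2(\sqrt\omega-1)^2=-Kv_1^2+O(v_1^3).
\end{equation*}
So the second coefficient is $-K$.

Now restore the term $\varepsilon u$ of \eqref{family}, where $\varepsilon=c\gamma^5/(4K^2)$. It adds $\varepsilon w$ to $\cF(w)$. Hence it adds $\varepsilon\bigl(4K+O(\gamma+|v|_1)\bigr)$ to $\dot v_3$, and $O(\varepsilon)$ to the other equations. We scale the variables by
\begin{equation*}
v_j=K^{-1}\gamma^{j+1}X_j\quad(j=1,2,3),\qquad y=\gamma^{5/2}Y .
\end{equation*}
For bounded $(X,Y)$ we have
\begin{equation*}
R_1,R_4=O(\gamma^4),\qquad R_2=O(\gamma^{9/2}),\qquad R_3=-K^{-1}\gamma^4X_1^2+O(\gamma^{9/2}).
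\end{equation*}
The same bounds hold for the derivatives in $(X,Y)$, by analyticity. With Lemma \ref{lem:tune}, this gives \eqref{system}. Since $e=Q_1/2+O(\gamma)$, it also gives the second relation of \eqref{small}.

The function $h(X,0)$ is even, and $\cA^{-1}$ is uniformly bounded from the even part of $\cY^0$ to $\cY^2$. We replace $Y$ by $Y+\gamma^{3/2}\cA^{-1}h(X,0)$. This cancels the term $\sqrt\gamma\,h(X,0)$ and creates only terms of order $\gamma^{3/2}$. The first relation of \eqref{small} follows.
\end{proof}

The variable $Y$ oscillates at a frequency of order $1/\gamma$. In a return map, whose time of flight depends on the initial point, this would produce a derivative of order $|Y|_1/\gamma$. We therefore work in a thin neighborhood of $Y=0$.

\begin{proposition}\label{prop:compare}
Let $s_1>1$, and let $(X^0,b,c)$ range over a compact set for which the solution $\bar X$ of \eqref{ode} with $\bar X(0)=X^0$ exists on $[0,s_1]$. Let $|Y^0|_1\le\gamma^{5/4}$. For small $\gamma$, the solution of \eqref{system} with data $(X^0,Y^0)$ exists on $[0,s_1]$. Uniformly as $\gamma\to0$:
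\begin{enumerate}
\item[(i)] $X-\bar X$ and its first derivatives in $s$, $X^0$ and $Y^0$ tend to $0$;
\item[(ii)] $\gamma^{-5/4}|Y(s)|_1$ and $\|D_{Y^0}Y(s)\|$ are at most $C_*e^{-c_*s}+o(1)$;
\item[(iii)] $D_{X^0}Y(s)$ and $Y_s(s)$ tend to $0$ in $H^1$, for $1\le s\le s_1$.
\end{enumerate}
The same holds, in the same coordinates, for \eqref{cgl} with any coefficients in a sufficiently small neighborhood of those of \eqref{family}. This neighborhood depends on $\gamma$.
\end{proposition}

\begin{proof}
Constants may depend on $s_1$. As long as $(X,Y)$ stays in a fixed ball, we have $X-\bar X=O(\sqrt\gamma)$ and $|h|_0\le C(\gamma+|Y|_1)$. Lemma \ref{lem:decay} then gives
\begin{equation}\label{Ybound}
|Y(s)-e^{s\cA/\gamma}Y^0|_1\le C\gamma^{3/2},\qquad\|Y\|_{L^2(0,s_1;H^2)}\le C\gamma^{5/4}.
\end{equation}
So the solution stays in the ball up to time $s_1$. Let $(\delta X,\delta Y)$ solve the linearized system with data of norm one. In the same way, $\delta Y-e^{s\cA/\gamma}\delta Y(0)=O(\sqrt\gamma)$, and $\delta X$ differs by $O(\sqrt\gamma)$ from the solution of the linearization of \eqref{ode}. This proves every assertion except the one about $Y_s$.

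By \eqref{Ybound} and the equation, $\|Y_s\|_{L^2(0,s_1;L^2)}\le C\gamma^{1/4}$. For $\theta<1$ close to $1$, put $(X^\theta,Y^\theta)(s)=(X,Y)(\theta s)$. The difference $Y^\theta-Y$ vanishes at $s=0$. It solves the equation of Lemma \ref{lem:decay} with the right hand side
\begin{equation*}
\sqrt\gamma\,\bigl(h(X^\theta,Y^\theta)-h(X,Y)\bigr)+(\theta-1)Y_s(\theta s).
\end{equation*}
Since $|X^\theta-X|\le C(1-\theta)$, we obtain $|Y^\theta-Y|_1\le C(1-\theta)\gamma^{1/4}$. Letting $\theta\to1$ gives $s|Y_s(s)|_1\le C\gamma^{1/4}$.

A change of size $\delta$ in the coefficients adds two kinds of terms to \eqref{system}. The first are analytic maps from the ball of $\R^3\times\cY^1$ to $\R^3\times\cY^0$. The second is a linear operator from $\cY^2$ to $\cY^0$, which comes from $m_0$. Both are of size $C(\gamma)\delta$. Since \eqref{maxreg} controls the norm of $L^2(0,s_1;H^2)$, they are absorbed in each of the above estimates when $\delta$ is small enough.
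\end{proof}

\section{The return map of the reduced equation}\label{sec:return}

The next lemma is proved in the appendix.

\begin{lemma}\label{lem:loop}
There is an analytic path $\epsilon\mapsto(b,c)$, defined near some $\epsilon_0$, with the following properties. The equilibrium $\xi=-\sqrt c$ of \eqref{jerk} has eigenvalues $\lambda_0$ and $\lambda_0(-\nu\pm i\varpi)$, where
\begin{equation*}
\lambda_0>0,\qquad\varpi>0,\qquad\tfrac12<\nu<1 .
\end{equation*}
For $\epsilon=\epsilon_0$, a branch of its unstable manifold is a homoclinic loop. For $\epsilon$ slightly larger, this branch misses the local stable manifold at the end of the corresponding excursion.
\end{lemma}

We extract the quadratic family from this loop by a rescaling of classical type.

\begin{proposition}\label{prop:rescale}
There is a compact set of parameters $(b,c)$ with the following property. For all $\eta\in(0,1)$ and $s_0>0$, it contains a continuous path along which \eqref{ode} has a continuous family of analytic cross sections, with coordinates $(\sx,\sw)\in[-5,5]\times[-1,1]$. The first return map is defined on $[-2,2]\times[-1,1]$, its time of flight exceeds $s_0$, and it is $\eta$-close in $C^1$ to
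\begin{equation*}
(\sx,\sw)\mapsto(M-\sx^2,0).
\end{equation*}
Here $M$ is a continuous function on the path, with range $[0,2]$.
\end{proposition}

\begin{proof}
We use the path of Lemma \ref{lem:loop}, on a short interval $[\epsilon_0,\epsilon_1]$. Near the equilibrium, choose analytic coordinates $(\zeta,z)\in\C\times\R$ in which the stable and unstable manifolds are $z=0$ and $\zeta=0$, and the loop leaves along $z>0$. Divide the vector field by a positive analytic function so that $\dot z=z$. By Poincar\'e's theorem, we may assume that the flow on $z=0$ is linear. Then
\begin{equation*}
\dot\zeta=\bigl(\Lambda+zB(z)\bigr)\zeta+O(|z||\zeta|^2),
\end{equation*}
where $\Lambda$ is the multiplication by $-\nu+i\varpi$ and $B$ is a real $2\times2$ matrix. The eigenvalues of $\Lambda$ do not differ by an integer, so an analytic substitution $\zeta\mapsto(1+zN(z))\zeta$ removes $B$. All these changes are analytic in $\epsilon$. After a dilation, the coordinates are valid on a large ball.

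Consider the orbit which starts on the cylinder $|\zeta|=1$ at $(e^{i\theta},Z)$, with $Z>0$ small. It reaches $z=1$ at time $-\ln Z$. Along it, the derivative of $e^{-\Lambda s}\zeta$ is $O(Ze^{(1-\nu)s})$. Since $\nu<1$, the orbit arrives at
\begin{equation*}
\zeta=Z^\nu e^{i(\theta-\varpi\ln Z)}+O(Z^{2\nu}).
\end{equation*}
The same argument applies to the complexified system when $\theta$ and $\ln Z$ have small imaginary parts. By Cauchy's estimates, the remainder keeps its order under $\partial_\theta$ and $Z\partial_Z$.

The passage along the loop, from $z=1$ back to the cylinder, is a local diffeomorphism. So the first return map to the cylinder, near the loop, is
\begin{equation*}
(\theta,Z)\mapsto\bigl(\theta_0+G_1(\theta,Z),\ \mu+G_2(\theta,Z)\bigr),
\end{equation*}
where
\begin{equation*}
G_1=O(Z^\nu),\qquad G_2=AZ^\nu\cos(\theta-\varpi\ln Z+\phi)+O(Z^{2\nu}),\qquad A>0 .
\end{equation*}
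These bounds persist under $\partial_\theta$ and $Z\partial_Z$. Everything is continuous in $\epsilon$, and Lemma \ref{lem:loop} gives $\mu(\epsilon_0)=0\ne\mu(\epsilon_1)$.

Apply the implicit function theorem, in the variables $(\theta,\ln Z)$, to the equations
\begin{equation*}
\theta=\theta_0+G_1,\qquad Z^{1-\nu}\partial_ZG_2=0 .
\end{equation*}
For large $n$ we get solutions $(\theta_n,Z_n)$, continuous in $\epsilon$, with $-\varpi\ln Z_n=n\pi+O(1)$. At these points $|G_2|$ is of exact order $Z_n^\nu$, its sign alternates with $n$, and
\begin{equation*}
Z_n^2\,\partial_Z^2G_2=-\bigl(\nu^2+\varpi^2+o(1)\bigr)G_2 .
\end{equation*}
Thus $d_n=-2/\partial_Z^2G_2(\theta_n,Z_n)$ is of exact order $Z_n^{2-\nu}$. Define $(\sx,\sw)$ by
\begin{equation*}
Z=Z_n+d_n\sx,\qquad\theta=\theta_n+d_nZ_n^{-1/2}\sw .
\end{equation*}
By Taylor's formula, the return map becomes
\begin{equation*}
(\sx,\sw)\mapsto(M_n-\sx^2,0)+O\bigl(Z_n^{1-\nu}+Z_n^{\nu-1/2}\bigr),\qquad
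M_n=\frac{\mu+G_2(\theta_n,Z_n)-Z_n}{d_n},
\end{equation*}
with the remainder measured in $C^1$. As $n\to\infty$, the remainder tends to $0$ and the time of flight tends to infinity.

Take $n$ of the parity for which $G_2(\theta_n,Z_n)$ and $\mu(\epsilon_1)$ have opposite signs. Then $M_n(\epsilon_0)$ and $M_n(\epsilon_1)$ tend to infinity with opposite signs. We fix a large $n$ and keep a closed subinterval on which the range of $M_n$ is $[0,2]$.
\end{proof}

\section{Existence of pulsating and chaotic pulses}\label{sec:main}

\begin{theorem}\label{thm:quadratic}
Let $0<\eta<1$. There are a continuous path $m:[0,1]\to\cM$ and a continuous surjection $M:[0,1]\to[0,2]$ such that the following holds for each $\lambda\in[0,1]$.

There is a piece $\Sigma$ of analytic hypersurface in $\cH^1$, with coordinates $(\sx,\sy)\in[-5,5]\times\B$, where $\B$ is a bounded closed convex neighborhood of $0$ in a Hilbert space. For all coefficients close enough to $m(\lambda)$, every profile which starts in $[-2,2]\times\B$ returns transversally to $\Sigma$, and stays meanwhile within $\eta$ of $Q$ in $H^1$. The first return map takes its values in $(-5,5)\times\frac12\B$, and
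\begin{equation}\label{P}
P(\sx,\sy)=\bigl(M(\lambda)-\sx^2,0\bigr)+r(\sx,\sy),\qquad\|r\|_{C^1}\le\eta .
\end{equation}
\end{theorem}

\begin{proof}
The order of the choices matters. The compact set of Proposition \ref{prop:rescale} determines the constants $C_*$ and $c_*$. Next we choose $s_0>2$ such that $C_*e^{-c_*(s_0-1)}\le\eta/8$. We then apply Proposition \ref{prop:rescale} with $\eta/8$ and $s_0$, and we fix the resulting path and sections. Only then do we let $\gamma$ be small. The path $m$ is given by the coefficients of \eqref{family}.

Let $\Sigma$ be the set of profiles for which $X$ lies in the section of Proposition \ref{prop:rescale} and $|Y|_1\le\gamma^{5/4}$. Thus
\begin{equation*}
\sy=(\sw,Y),\qquad\B=[-1,1]\times\{Y\in\cY^1:\ |Y|_1\le\gamma^{5/4}\}.
\end{equation*}
By compactness, we may apply Proposition \ref{prop:compare} slightly beyond the return time of \eqref{ode}. By part (i) and the implicit function theorem, $X$ returns transversally to the section. The return time and the components $(\sx,\sw)$ of $P$ converge in $C^1$ to those of \eqref{ode} as $\gamma\to0$, uniformly along the path.

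By part (ii), $|Y|_1\le\gamma^{5/4}/2$ at the return. The derivative of the $Y$ component of $P$ is the derivative of $Y$ at fixed time, plus $Y_s$ times the derivative of the return time. By (ii) and (iii), its norm is at most $\eta/8+o(1)$. Finally, $|w-Q|_1=O(\gamma)$ by \eqref{small}.
\end{proof}

Since the domain is unbounded, compactness and localization require a separate argument.

\begin{lemma}\label{lem:local}
In Theorem \ref{thm:quadratic}, with $\gamma$ small enough, there are $C,\delta>0$ with the following property. Let $w(t)$ be the profile of a solution whose iterates under $P$ all lie in $[-2,2]\times\B$. Then, for all $t\ge0$ and $L\ge0$,
\begin{equation}\label{tail}
\int_{|x|>L}|w(t)|^2\le C\bigl(e^{-\delta t}+e^{-\delta L}\bigr),\qquad
|w_{\mathrm{odd}}(t)|_1+|\dot x_0(t)|\le Ce^{-\delta t}.
\end{equation}
Moreover, the range of $P$ is bounded in $H^2$.
\end{lemma}

\begin{proof}
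The profile satisfies
\begin{equation*}
w_t=m_0w''+(m_1-i\Omega)w+Vw'+m_2|w|^2w+m_3|w|^4w
\end{equation*}
with bounded $V$. We have $\Re m_1\sim-\gamma$ and $\Re m_2\sim\pi\gamma$, and $w$ is uniformly close to $Q$. Hence $\Re m_1+|w|^2\Re m_2\le-\gamma/2$ outside a fixed interval. Put $\varphi=\min(1,e^{\delta(|x|-L)})$, so that $|\varphi'|\le\delta\varphi$, and take the product of the equation with $\varphi^2w$. If $\delta$ is small compared with $\gamma$, the terms which contain $\varphi'$ are absorbed by the diffusion and the damping. We get
\begin{equation*}
\frac d{dt}|\varphi w|_0^2\le-\frac\gamma2|\varphi w|_0^2+Ce^{-2\delta L},
\end{equation*}
which gives the first estimate.

By the reflection symmetry, the odd part of $h(X,Y)$ is bounded by $C|Y_{\mathrm{odd}}|_1$. Apply \eqref{maxreg} to $Y_{\mathrm{odd}}$. The right hand side $\sqrt\gamma\,h_{\mathrm{odd}}$ is absorbed, uniformly in $s_1$, and so are the terms due to a small change of the coefficients. Thus $w_{\mathrm{odd}}=\gamma^{5/2}Y_{\mathrm{odd}}$ decays exponentially. So does $\dot x_0=V(w)$, since $V$ vanishes on even profiles.

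The last assertion follows from Proposition \ref{prop:compare}(iii) and from elliptic regularity in the equation for $Y$.
\end{proof}

Let $M\in(0,2)$ be such that $f_M(\sx)=M-\sx^2$ has an attracting cycle. Let $K_M$ be the closure of the set of its repelling periodic points in $[-M,M]$. It is classical \cite[Chapter III]{MvS} that $f_M(K_M)=K_M$ and that $K_M$ is expanding: there are $C>0$ and $\theta>1$ such that
\begin{equation}\label{expanding}
|(f_M^j)'|\ge C^{-1}\theta^j\quad\text{on }K_M,\qquad j\ge0 .
\end{equation}
We denote by $\hat K_M$ the compact set of two-sided orbits of $f_M$ in $K_M$.

\begin{theorem}\label{thm:chaos}
Let $M\in(0,2)$ be such that $f_M$ has an attracting cycle, of least period $n$, and let $\eta>0$. There is a nonempty open subset of $\cM$ on which \eqref{cgl} has the following properties.
\begin{enumerate}
\item[(i)] There is an invariant set $\mathfrak A\subset H^1$, compact modulo phase and translation, which attracts a neighborhood of itself. Every solution in $\mathfrak A$ is even about a fixed point $x_0$, its profile stays within $\eta$ of $Q$, and $|u(x,t)|\le Ce^{-\delta|x-x_0|}$ on $\R^2$, for some $C,\delta>0$.
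\item[(ii)] The set $\mathfrak A$ contains a solution $e^{i\omega t}v(x,t)$, where $v$ is periodic in $t$ and $|v|$ is not constant in $t$. It corresponds to a cycle of $P$ of least period $n$. Every solution which starts close to it in $H^1$ converges exponentially to one of its translates in time, space and phase.
\item[(iii)] The set $\mathfrak A\cap\Sigma$ contains a compact set on which $P$ is topologically conjugate to the shift on $\hat K_M$. On this set, $\|DP^j\|$ grows exponentially with $j$.
\end{enumerate}
\end{theorem}

\begin{proof}
We decrease $\eta$ as needed, in a way that depends only on $M$. We take the coefficients in the neighborhood of $m(\lambda)$ given by Theorem \ref{thm:quadratic}, where $M(\lambda)=M$.

(i) Choose $R$ with $M<R<\frac12(1+\sqrt{1+4M})$. Then $R<2$, and $f_M$ maps $[-R,R]$ into its interior. So $P$ maps $\mathcal D=[-R,R]\times\B$ into a closed subset of the interior of $\mathcal D$. By Lemma \ref{lem:local}, every sequence $P^{j_k}(w_k)$ with $w_k\in\mathcal D$ and $j_k\to\infty$ is bounded in $H^2$ and has uniformly small tails in $L^2$. It is therefore relatively compact in $H^1$. It follows that $\bigcap_j\overline{P^j(\mathcal D)}$ is compact and invariant, and that it attracts $\mathcal D$.

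Let $\mathfrak A$ be the union of the orbits through this set, together with their translates in space and phase. Each of these orbits crosses the interior of $\mathcal D$ transversally at a positive time. By continuity and compactness, so does every orbit which starts near $\mathfrak A$. Hence $\mathfrak A$ attracts a neighborhood of itself.

The solutions in $\mathfrak A$ are defined for all times, so we can let the initial time tend to $-\infty$ in \eqref{tail}. Their profiles are thus even, $x_0$ is constant, and $\int_{|x|>L}|w|^2\le Ce^{-\delta L}$. Together with the $H^1$ bound, this gives the pointwise estimate, with a smaller $\delta$.

(ii) Let $I_0$ be a small closed interval centered at a point of the cycle. On $I_0\times\B$, the map $P^n$ is $C^1$-close to $(f_M^n(\sx),0)$, so it is a contraction of this set. Its fixed point has least period $n$. The corresponding profile is periodic and even, so the solution has the stated form. On $\Sigma$, the return time and the increments of $\vartheta$ and $x_0$ are $C^1$ functions. Along a nearby orbit, their deviations from the periodic values therefore form geometrically convergent series, whose sums are the three shifts. By \eqref{small},
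\begin{equation*}
|w(0,t)|=|U(0)|+\frac{\gamma^2}{4K}X_1(\gamma t)+O(\gamma^{5/2}).
\end{equation*}
The oscillation of $X_1$ during one return is bounded below independently of $\gamma$. So the height of the pulse is not constant.

(iii) Let $(k_j)\in\hat K_M$, and write $r=(r_1,r_2)$ in \eqref{P}. The sequence $(k_j+a_j,\sy_j)$ is an orbit of $P$ if and only if
\begin{equation}\label{shadow}
a_{j+1}+2k_ja_j=-a_j^2+r_1(k_j+a_j,\sy_j),\qquad\sy_{j+1}=r_2(k_j+a_j,\sy_j).
\end{equation}
By \eqref{expanding}, for any bounded sequence $(e_j)$, the equation $a_{j+1}+2k_ja_j=e_j$ has the unique bounded solution
\begin{equation*}
a_j=-\sum_{l\ge0}\frac{e_{j+l}}{(f_M^{l+1})'(k_j)},
\end{equation*}
and $\sup|a_j|\le C_1\sup|e_j|$. So for small $\eta$, \eqref{shadow} is a fixed point problem for a contraction on the set of sequences with $|a_j|\le2C_1\eta$ and $\sy_j\in\B$.

The unique solution commutes with the shift. It is a uniform limit of iterates which are continuous for the product topology, so it depends continuously on $(k_j)$. By \eqref{expanding}, two distinct elements of $\hat K_M$ differ by a fixed amount at some index, so they give distinct orbits when $\eta$ is small. Distinct orbits have distinct points at $j=0$, because $P$ is a first return map and \eqref{cgl} has the backward uniqueness property (its solutions are analytic in $t>0$). Hence $(k_j)\mapsto(k_0+a_0,\sy_0)$ is the required conjugacy.

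Finally, $|k_j|$ is bounded below by \eqref{expanding}. Along these orbits $DP$ therefore preserves the cone $|\delta\sy|\le|\delta\sx|$, where it multiplies $|\delta\sx|$ by at least $2|k_j|(1-C\eta)$. The exponential growth follows from \eqref{expanding}.
\end{proof}

For every $n$, the family $f_M$, $0<M<2$, contains a map with an attracting cycle of least period $n$. For $M=1.7548\ldots$, the critical point has period three, and $\hat K_M$ is the shift on sequences without two consecutive $1$'s, whose entropy is $\ln\frac{1+\sqrt5}2$; see \cite[Chapter II]{MvS} for these facts. This gives the second theorem of the introduction. Given finitely many values of $M$, the same $\eta$, and hence the same path, serves for all of them.

\section{Appendix. A homoclinic loop}

We prove Lemma \ref{lem:loop}. Consider
\begin{equation}\label{abc}
\xi'''+a\xi''+b\xi'+\xi^2=c,
\end{equation}
and let $O_\pm$ be the equilibria $\xi=\pm\sqrt c$. The substitution $\xi\mapsto\lambda^3\xi(\lambda\,\cdot)$ changes $(a,b,c)$ into $(\lambda a,\lambda^2b,\lambda^6c)$, so any $a>0$ can be scaled to $2$. We start from
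\begin{equation}\label{base}
a=0,\qquad b=2p-1,\qquad c=p^2,\qquad p=\tfrac{15}{11}.
\end{equation}
The eigenvalues at $O_-$ are then $1$ and $-\frac12\pm i\varpi_0$, with $\varpi_0^2=109/44$. Those at $O_+$ are their opposites. The Kuramoto-Tsuzuki solution
\begin{equation*}
\xi_1=\tfrac{15}{22}\bigl(11T^3-9T\bigr),\qquad T=\tanh(s/2),
\end{equation*}
goes from $O_-$ to $O_+$ along their one dimensional invariant manifolds.

\begin{lemma}\label{lem:break}
There is a line $(a,b,c)=(\epsilon,2p-1+\epsilon b_1,p^2+\epsilon c_1)$ on which the connection $\xi_1$ is broken for all small $\epsilon\ne0$.
\end{lemma}

\begin{proof}
We adapt an argument used in \cite{Pe} to exclude embedded eigenvalues. The splitting of the two manifolds, measured in the plane $\xi=0$ near $s=0$, is analytic in $(a,b,c)$. So it is enough to show that it does not vanish identically.

Suppose that it does. For $q$ near $p$, there is then a connection $\xi_{(q)}$ at $(0,2q-1,q^2)$, with $\xi_{(q)}(0)=0$. At these parameters the real eigenvalues are still $\pm1$. So $\xi_{(q)}$ is analytic in $(e^{\mp s},q)$ near $s=\pm\infty$. Therefore $\chi=\partial_q\xi_{(q)}|_{q=p}$ is a holomorphic function of $T$ near $[-1,1]$. It solves
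\begin{equation*}
\chi'''+b\chi'+2\xi_1\chi=2p-2\xi_1',\qquad\text{where}\quad\frac d{ds}=\frac{1-T^2}2\,\frac d{dT}.
\end{equation*}
This equation has no finite singular point other than $T=\pm1$, and infinity is a regular singular point. Hence $\chi$ is entire and of polynomial growth, so it is a polynomial. Its odd part solves the same equation.

The operator on the left maps $T^n$ to $\bigl(15-\frac18n(n+1)(n+2)\bigr)T^{n+3}$ plus lower terms, and this coefficient does not vanish for odd $n$. The right hand side has the leading term $\frac{45}2T^4$. So the odd part of $\chi$ must be $\frac{30}{19}T$. But at $T=1$ the equation requires the value $1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:back}
At the parameters \eqref{base}, the two dimensional manifolds $W^u(O_+)$ and $W^s(O_-)$ meet transversally along some orbit.
\end{lemma}

\begin{proof}
Put $y=\xi+p$ and $k=2p$. Equation \eqref{abc} is equivalent to
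\begin{equation}\label{factor}
y''+y'+ky=Z,\qquad Z'=Z-y^2 .
\end{equation}
Once $Z$ is negative, it stays negative. For $\beta\in[0,2]$, consider the solution with
\begin{equation*}
y(0)=p,\qquad y'(0)=\beta-kp,\qquad Z(0)=\beta .
\end{equation*}
Then $\xi(0)=\xi''(0)=0$, so $\xi$ is odd. Let $R=5/4$. For $s\le1/10$ and as long as $y\ge R$, we have $Z\le2e^s<kR$. So $e^sy'$ decreases, and $y'<-3/2$. Hence $y$ reaches $R$ at a time $s_\beta<1/10$, which is continuous in $\beta$.

\emph{Claim.} If $s>s_\beta$ and $0\le Z\le R^2$ on $[s_\beta,s]$, then $|y(s)|<R$ and $y'(s)<3.02$.

Indeed, $Z\ge0$ on all of $[0,s]$. Between two zeros of $y'$, we regard $y'$ as a function of $y$. We compare a descent with the linear oscillator $Z=0$, and an ascent with the linear oscillator $Z=R^2$. In half a period, the amplitude of these oscillators is multiplied by $\varrho=e^{-\pi/(2\varpi_0)}<0.369$. There are three cases.
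\begin{itemize}
\item The first descent lies above the orbit of the oscillator $Z=0$ through $(p,-kp)$. Along that orbit $y'^2+yy'+ky^2=k^2p^2e^{-s}$, and $y'$ first vanishes at $s_*=(\pi-\arctan2\varpi_0)/\varpi_0>1.193$. Hence $y\ge-p\sqrt k\,e^{-s_*/2}>-1.241$.
\item An ascent which starts at rest in $[-R,R]$ stays below $R^2/k+\varrho(R+R^2/k)<1.246$. During it, $y'^2+k(y-R^2/k)^2$ decreases, so $y'\le\sqrt k\,(R+R^2/k)<3.02$.
\item A descent which starts at rest in $[-R,R]$ stays above $-\varrho R$.
\end{itemize}
This proves the claim.

Let $B_+$ be the set of $\beta$ for which $Z>R^2$ at some time $s\ge s_\beta$. Let $B_-$ be the set of the other $\beta$ for which $Z$ becomes negative. Clearly $B_+$ is open. By the claim and \eqref{factor}, if $Z$ reaches $R^2$ at some time $s\ge s_\beta$, then it exceeds $R^2$; so $B_-$ is open too. We have $0\in B_-$, and $2\in B_+$ because $2>p^2$. By connectedness, some $\beta$ belongs to neither set. For $s>0$, the corresponding solution $\xi_2$ is negative and bounded with its derivatives, and $\xi_2'<3.02$.

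For any function $\psi$, put $W[\psi]=\psi\psi''-\frac12\psi'^2+\frac b2\psi^2$. Then $W[\psi]'=\psi(\psi'''+b\psi')$. In particular
\begin{equation*}
W[\xi_2']'=-2\xi_2\xi_2'^2\ge2(p-R)\xi_2'^2\qquad\text{for }s\ge s_\beta .
\end{equation*}
By LaSalle's principle, $\xi_2$ tends to $O_-$. Being odd, it comes from $O_+$.

Suppose that the intersection along $\xi_2$ is not transverse. Then the adjoint equation $\psi'''+b\psi'-2\xi_2\psi=0$ has a nonzero solution which decays exponentially at both ends. The function $W[\psi]$ tends to $0$ at both ends, and $W[\psi]'=2\xi_2\psi^2$. So $W[\psi]$ increases for $s<0$ and decreases for $s>0$, and it is positive everywhere. Hence $\psi$ has no zero. On the other hand,
\begin{equation*}
\bigl(\partial_s^3+b\partial_s+2\xi_2\bigr)(3\xi_2+s\xi_2')=6p^2-2b\xi_2' .
\end{equation*}
The right hand side is positive, since $\xi_2'$ is even and $3p^2/b>3.2$. It cannot be orthogonal to $\psi$, which is a contradiction.
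\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:loop}]
We move along the line of Lemma \ref{lem:break}. Near $O_+$, take coordinates $(\zeta,z)\in\C\times\R$, analytic in $\epsilon$, in which the unstable and stable manifolds are $z=0$ and $\zeta=0$, and the linear part of $\dot\zeta$ is a complex multiple of $\zeta$. In a small cylinder $|\zeta|\le\delta$, $|z|\le\delta$, the modulus $|\zeta|$ increases, $|z|$ decays exponentially, and, for a suitable orientation, $\arg\zeta$ increases at a rate bounded below.

The unstable branch of $O_-$ which continues $\xi_1$ enters the cylinder at a point $\zeta(\epsilon)$. This function is analytic and vanishes at $\epsilon=0$, but not identically. So its argument stays bounded as $\epsilon\to0^+$, while the time spent in the cylinder tends to infinity. The branch therefore leaves through $|\zeta|=\delta$ at a height $z(\epsilon)\to0$, with a continuously defined argument $\theta(\epsilon)\to+\infty$.

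By Lemma \ref{lem:back}, $W^s(O_-)$ meets $|\zeta|=\delta$, near the orbit $\xi_2$, along a continuous graph $\arg\zeta=\phi(z,\epsilon)$. The branch is homoclinic whenever
\begin{equation*}
\theta(\epsilon)-\phi\bigl(z(\epsilon),\epsilon\bigr)=2\pi j .
\end{equation*}
For each large integer $j$, this equation has a solution in a fixed small interval $(0,\bar\epsilon\,]$. Let $\epsilon_0$ be the largest one. Then $\epsilon_0\to0$ as $j\to\infty$, and the loop is broken for $\epsilon$ slightly larger than $\epsilon_0$.

The sum of the eigenvalues at $O_-$ is $-a=-\epsilon$, so $2\nu=1+\epsilon/\lambda_0$. Thus $\frac12<\nu<1$ when $j$ is large. Scaling $a$ to $2$ completes the proof.
\end{proof}

\end{document}
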